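\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\title[Global volume comparison]{Global volume comparison for plurisubharmonic functions on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\omega)$ be a compact K\"ahler manifold whose Ricci curvature is at least that of the Fubini--Study metric. The Bishop--Gromov inequality with model $\mathbb P^n$ can fail for large geodesic balls of $M$. We prove that it holds at every radius once the distance function is replaced by an extremal $\omega$-plurisubharmonic function. From this we obtain the best constants in Tian's exponential integrability estimate, in the mean value inequality for K\"ahler potentials, and in the pointwise upper bound for Bergman kernels.
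\end{abstract}
\maketitle

\section{\bf Introduction}

A lower bound for the Ricci curvature controls the growth of volume, and much of the analysis on a manifold is built on this control. Its classical form is due to Bishop and Gromov.

\begin{theorem}
Let $M^k$ be a complete Riemannian manifold with $Ric\geq (k-1)K$, and let $p\in M$. Then $Vol(B_p(r))$, divided by the volume of a ball of radius $r$ in the simply connected space form of curvature $K$, is nonincreasing in $r$.
\end{theorem}

For a K\"ahler manifold the natural models are the complex space forms. Li and Wang \cite{LW} proved the comparison with these models under a lower bound for the bisectional curvature. G. Liu \cite{L1} asked what remains under a lower bound for the Ricci curvature alone, and gave a local answer.

\begin{theorem}[\cite{L1}]
Let $M$ be a K\"ahler manifold with real analytic metric and $Ric\geq K$, and let $p\in M$. Then $Vol(B_p(r))$, divided by the volume of a ball of radius $r$ in the complex space form with $Ric=K$, is nonincreasing for $r<r_0(p,M)$.
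\end{theorem}

When $K>0$, the restriction on $r$ cannot be removed, as a product of projective lines shows \cite{L1,L2}. One global consequence of Theorem 1 does survive: $\mathbb P^n$ has the largest total volume. This is a theorem of K. Zhang \cite{Z}, which followed the work of Berman and Berndtsson \cite{BB} and of Fujita \cite{F} on K\"ahler--Einstein manifolds. Datar and Seshadri \cite{DS} and Lyu and Zhang \cite{LZ} have recently refined it to bounds for the number of holomorphic sections. Our aim is a monotonicity theorem that connects the infinitesimal geometry at a point with the total volume, as Theorem 1 does.

We normalize the curvature bound as
\begin{equation}\label{ric}
Ric(\omega)\geq (n+1)\omega,\qquad n=\dim_{\mathbb C}M.
\end{equation}
Equality holds for $\omega_{FS}=\ddb\log(1+|z|^2)$ on $\mathbb P^n$, and $\int\omega_{FS}^n=(2\pi)^n$. Let $\mu=\omega^n/\int_M\omega^n$. Let $\PSH(\omega)$ be the set of quasi-plurisubharmonic functions $\psi\not\equiv-\infty$ with $\omega+\ddb\psi\geq0$.

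On $\mathbb P^n$, the geodesic balls about the origin are the sets $\{\psi_{FS}>-s\}$, where
$$\psi_{FS}=-\log(1+|z|^2)=2\log\cos(r/\sqrt2)\in \PSH(\omega_{FS}).$$
Their normalized volumes are
$$v_{FS}(s)=(1-e^{-s})^n.$$
Under the bisectional curvature bound, the same function of the distance is $\omega$-plurisubharmonic on $M$, by the complex Hessian comparison \cite{LW,TY}. Under \eqref{ric} alone it need not be. We therefore keep the plurisubharmonicity and give up the distance. For $p\in M$ and $s\geq0$, define
\begin{equation}\label{defV}
V_p(s)=\inf\Big\{\int_M(\psi+s)_+\,d\mu\ :\ \psi\in\PSH(\omega),\ \psi(p)\geq0\Big\}.
\end{equation}
The integral equals $\int_{-\infty}^s\mu\{\psi>-t\}\,dt$, so the derivative of $V_p$ plays the role of the volume of a ball. Here is the main result.

\begin{theorem}\label{main}
Let $(M^n,\omega)$ be a compact connected K\"ahler manifold satisfying \eqref{ric}, and let $p\in M$. Then $V_p$ is continuously differentiable on $(0,\infty)$, and $v_p=V_p'$ satisfies
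$$\frac{v_p(b)}{v_p(a)}\leq\frac{v_{FS}(b)}{v_{FS}(a)}\qquad\text{for all }0<a<b.$$
The quotient $v_p(s)/v_{FS}(s)$ tends to $(2\pi)^n/\int_M\omega^n$ as $s\to0$, and to $1$ as $s\to\infty$. It equals $1$ for some $s$ if and only if $(M,\omega)$ is holomorphically isometric to $(\mathbb P^n,\omega_{FS})$.

The infimum in \eqref{defV} is attained, and every minimizer $\psi$ satisfies
$$\mu\{\psi>-s\}\leq v_p(s)\leq\mu\{\psi\geq-s\}.$$
\end{theorem}

\begin{remark}
Comparing the two limits gives Zhang's inequality $\int_M\omega^n\leq(2\pi)^n$. Our proof does not use that inequality, but we quote its equality case. Theorem \ref{main} is not a statement about geodesic balls. In particular, we do not decide whether \eqref{ric} bounds the volume of every geodesic ball by that of the corresponding ball in $\mathbb P^n$. Nor do we treat $K\leq0$.
\end{remark}

Since \eqref{defV} is an infimum, Theorem \ref{main} says something about every K\"ahler potential.

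\begin{theorem}\label{mean}
Assume \eqref{ric}. Let $\psi\in\PSH(\omega)$ with $\sup\psi=0$. For every convex nondecreasing function $\Phi:\mathbb R\to\mathbb R$,
$$\int_M\Phi(\psi)\,d\mu\geq\int_{\mathbb P^n}\Phi(\psi_{FS})\,d\mu_{FS}.$$
In particular,
$$\int_M(-\psi)\,d\mu\leq\sum_{j=1}^n\frac1j,\qquad\qquad \int_Me^{d\psi}\,d\mu\geq\prod_{j=1}^n\frac{j}{j+d}\quad(d>0).$$
If $\Phi$ is bounded below and $\Phi''>0$, equality can occur only on $(\mathbb P^n,\omega_{FS})$.
\end{theorem}

Tian \cite{T} proved that $\int e^{-a\psi}$ is bounded uniformly in $\psi$ when $a$ is small. Under \eqref{ric}, every $a<1$ is known to be allowed \cite{FO,BJ}. We determine the best bound.

\begin{theorem}\label{alpha}
Assume \eqref{ric}. Let $\psi\in\PSH(\omega)$ with $\sup\psi=0$. For $0<a<1$,
$$\int_Me^{-a\psi}\,d\mu\leq\prod_{j=1}^n\frac{j}{j-a}.$$
Equality holds for $\psi_{FS}$, and can occur only on $(\mathbb P^n,\omega_{FS})$.
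\end{theorem}

For real $d>0$, write $\binom{n+d}{n}=\prod_{j=1}^n(1+d/j)$.

\begin{cor}\label{berg}
Assume \eqref{ric}. Let $E$ be a Hermitian holomorphic vector bundle whose curvature is at most $d\,\omega\otimes \mathrm{Id}$ in the sense of Griffiths. Then every holomorphic section $\sigma$ satisfies
$$\sup_M|\sigma|^2\leq\binom{n+d}{n}\int_M|\sigma|^2\,d\mu .$$
Equality for one $\sigma\neq0$ forces $(M,\omega)=(\mathbb P^n,\omega_{FS})$. Moreover, $\dim H^0(M,E)\leq \mathrm{rank}(E)\binom{n+d}{n}$.
\end{cor}

\begin{remark}
The dimension bound is due to Lyu and Zhang \cite{LZ} for the powers of $-K_M$ on a K-semistable Fano manifold. For line bundles under \eqref{ric}, the bound $\frac1{n!}(d+\frac{n+1}2)^n$ is proved in \cite{DS} by counting jets. The new part of Corollary \ref{berg} is the pointwise estimate, which bounds the Bergman kernel itself and not only its integral.
\end{remark}

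The proof runs as follows. We approximate \eqref{defV} by a minimum problem for sections of a high power of a line bundle. The second variation at a minimizing section bounds $V_p''$ from above in terms of the norm of an orthogonal projection onto holomorphic sections. A weighted Bochner--Kodaira inequality then bounds this norm from below, with a constant that is sharp in the limit. The curvature of $M$ enters this inequality only through the Ricci tensor.

Several ideas are borrowed. Differential inequalities for a function defined by a minimum problem are familiar from the isoperimetric profile \cite{BaP}. The use of a defining function as a weight in the Bochner--Kodaira formula comes from the Ohsawa--Takegoshi theorem \cite{OT,B1}. Extremal problems for sections in non-Hilbert norms appear in \cite{BP}. On the homogeneous models, sharp inequalities for convex functionals of holomorphic sections were proved in \cite{LS,K}.

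In section 2 we fix notation and state two propositions, an $L^2$ estimate and a differential inequality for $V_p$. They are proved in sections 3 and 4. Section 5 contains the proof of Theorem \ref{main}, and section 6 its consequences. Section 7 discusses two examples.

\section{\bf Basic set up}

Write $\omega=\sqrt{-1}g_{i\overline j}dz^i\wedge d\overline z^j$. Integrals without an indicated measure are taken over $M$ with respect to $\mu$. For a $(1,0)$ vector field $X$ and a real function $f$, put
$$\dv X=\nabla_iX^i,\qquad |X|^2=g_{i\overline j}X^i\overline{X^j},\qquad \nabla f=g^{i\overline j}f_{\overline j}\,\partial_i .$$
Thus $\langle X,\nabla f\rangle=X(f)$ and $\dv\nabla f=g^{i\overline j}f_{i\overline j}$. We fix $p$ and write $V=V_p$.

We use the following standard facts \cite{GZ}. There is a constant $C_0$ such that
\begin{equation}\label{C0}
\sup\psi\leq\int\psi+C_0\qquad\text{for all }\psi\in\PSH(\omega).
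\end{equation}
A sequence in $\PSH(\omega)$ with bounded suprema has a subsequence $\psi_j$ converging in $L^1$. Its limit $\psi\in\PSH(\omega)$ satisfies $\psi(p)\geq\limsup\psi_j(p)$.

\begin{lemma}\label{basic}
The infimum in \eqref{defV} is attained. The function $V$ is convex, nondecreasing, $1$-Lipschitz, and positive on $(0,\infty)$. It satisfies $V(0)=0$, $s-C_0\leq V(s)\leq s$, and
\begin{equation}\label{small}
\lim_{s\to0}\frac{(n+1)V(s)}{s^{n+1}}=\frac{(2\pi)^n}{\int_M\omega^n}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{C0}, a minimizing sequence has bounded suprema, so a minimizer exists. The integral in \eqref{defV} is jointly convex in $(\psi,s)$, and is nondecreasing and $1$-Lipschitz in $s$. The admissible set is convex. So $V$ has the same three properties. The choice $\psi=0$ gives $V(s)\leq s$, and \eqref{C0} gives $V(s)\geq s-C_0$.

Choose coordinates at $p$ in which $\omega=\ddb\rho$ with $\rho=|z|^2+O(|z|^3)$. Let $\omega_E=\ddb|z|^2$, so that $\{|z|^2<t\}$ has $\omega_E^n$-measure $(2\pi t)^n$. Fix $\epsilon>0$, take $s$ small, and let $B=\{(1+\epsilon)|z|^2<s\}$. For an admissible $\psi$, the function $\psi+\rho$ is plurisubharmonic, so its mean over $B$ is nonnegative. Hence
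$$\int_M(\psi+s)_+\,\omega^n\geq(1-\epsilon)\int_B(s-\rho)\,\omega_E^n\geq\frac{1-\epsilon}{(1+\epsilon)^n}\,\frac{(2\pi)^ns^{n+1}}{n+1}.$$
For the opposite bound, use the function equal to $\max(-\rho,-s)$ near $p$ and to $-s$ elsewhere. This proves \eqref{small}, and with it the positivity of $V$.
\end{proof}

Call $\omega$ \emph{rational} if $[\omega]/2\pi\in H^2(M,\mathbb Q)$. In that case, for every positive multiple $m$ of a fixed integer, there is a Hermitian line bundle $L_m$ with curvature $m\omega$. To a nonzero holomorphic section $S$ of $L_m$ we attach
$$u=u_S=\frac1m\log|S|^2\in\PSH(\omega).$$
Away from the zeros of $S$ we have $u_{i\overline j}=-g_{i\overline j}$.

We need two smooth approximations of $u_+$. Put $x=e^{mu}$, and let a prime denote the derivative in $u$. Define
$$G=\frac1m\log(1+x),\qquad w=G'=\frac{x}{1+x},\qquad\text{so that}\quad w'=\frac{mx}{(1+x)^2}.$$
Define $H$ by
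\begin{equation}\label{defH}
H''=e^{-G}w',\qquad H(-\infty)=H'(-\infty)=0.
\end{equation}
Explicitly, $H'=\frac m{m+1}\big(1-(1+x)^{-1-1/m}\big)$. Since $H''\leq w'$ and $H'\geq\frac m{m+1}w$, the quotient $\theta=H'/w$ satisfies
\begin{equation}\label{theta}
\frac m{m+1}\leq\theta\leq1,\qquad\text{and hence}\qquad \frac m{m+1}u_+\leq\frac m{m+1}G\leq H\leq G.
\end{equation}
Each of $G,w,w',H,H',H''$ is $x$ times a smooth positive function of $x\in[0,\infty)$. We regard them as smooth functions on $M$ by setting $x=|S|^2$.

\begin{prop}\label{L2}
Let $\omega$ be rational and satisfy \eqref{ric}. Let $S$ be a nonzero holomorphic section of $L_m$ with $u_S\leq A$. Then there is a holomorphic section $T$ of $L_m$ such that $h=T/S$ satisfies
$$\int H'h=\int H''|h|^2\geq\frac{n+1}n\int(e^G-1)-\frac Cm,$$
where $C$ depends only on $n$ and $A$.
\end{prop}

Set
\begin{equation}\label{defJ}
J(s)=V(s)+\int_0^se^{s-t}V(t)\,dt.
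\end{equation}

\begin{prop}\label{visc}
Assume \eqref{ric}. Let $\phi$ be a smooth function near $s>0$ with $\phi\leq V$ and $\phi(s)=V(s)$. Then
$$(n+1)\,\phi''(s)\,J(s)\leq n\,\phi'(s)^2.$$
\end{prop}

\section{\bf The proof of proposition \ref{L2}}

\subsection*{The choice of $T$}
For holomorphic sections $T_1,T_2$, put $h_i=T_i/S$. The functions
$$H'h_1=\frac{H'}x\langle T_1,S\rangle,\qquad H''h_1\overline{h_2}=\frac{H''}x\langle T_1,T_2\rangle$$
are smooth on $M$. The integral of the second is an inner product on $H^0(M,L_m)$. So there is a unique $T$ such that $h=T/S$ satisfies
\begin{equation}\label{riesz}
\int H'h_1=\int H''h_1\overline h\qquad\text{for all }T_1.
\end{equation}
Taking $T_1=T$ gives the equality in the proposition.

Let $a=we^{-G}$, and give $L_m$ the smooth metric $(a/x)|\cdot|^2$. The section
$$\sigma=n\frac{H'}aS-n\frac{H''}aT$$
is smooth. By \eqref{riesz}, it is orthogonal to $H^0(M,L_m)$ in this metric. Hodge theory gives a smooth $L_m$-valued $(0,1)$-form $\alpha$ with $\db\alpha=0$ and $\db^*\alpha=-\sigma$.

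On $\{S\neq0\}$, define the vector fields
$$X=g^{i\overline j}\,\frac{\alpha_{\overline j}}{S}\,\partial_i,\qquad Y=e^{-G}X,$$
and the complex valued functions
$$D=\dv Y,\qquad N=Y(u),\qquad R=D-n\theta.$$
In the frame $S$ the metric has weight $a$, so $\db^*\alpha=-a^{-1}\dv(aX)\,S$. Since $aX=wY$, the equation for $\alpha$ reads $wD+w'N=nH'-nH''h$. Equivalently, $wR+w'N=-nH''h$. By \eqref{defH},
\begin{equation}\label{norm}
n^2H''|h|^2=e^G\Big(\frac{w^2}{w'}|R|^2+2w\re(R\overline N)+w'|N|^2\Big).
\end{equation}

The fields $xY$ and $x\nabla u$ extend smoothly to $M$. The functions $xD$, $xN$, $x|Y|^2$ and $x|\nabla u|^2$ are bounded. Let $\chi$ be a smooth function of $x\in[0,\infty)$ that vanishes at $0$. The divergence theorem, applied to $\chi Y$ and to $\chi\nabla u$, gives
\begin{equation}\label{div}
\int\chi'N=-\int\chi D,\qquad\qquad\int\chi'|\nabla u|^2=n\int\chi.
\end{equation}

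\subsection*{The Bochner--Kodaira inequality}
Now let $\kappa=Ge^{-G}$, and give $L_m$ a second smooth metric, $(\kappa/x)|\cdot|^2$. Its curvature on $\{S\neq0\}$ is
$$\Theta=-\ddb\log\kappa=\frac{\kappa'}{\kappa}\,\omega-(\log\kappa)''\sqrt{-1}\partial u\wedge\db u .$$
Since $\alpha$ is $\db$-closed, the Bochner--Kodaira formula on the compact manifold $M$ gives
$$\int\kappa\,\Big|\dv X+\frac{\kappa'}{\kappa}X(u)\Big|^2\geq\int\kappa\,(Ric+\Theta)(X,\overline X).$$
Both integrands extend smoothly to $M$. Using \eqref{ric} and expanding the square, we get
$$\int\Big(\kappa|\dv X|^2+2\kappa'\re\big(\dv X\,\overline{X(u)}\big)+\kappa''|X(u)|^2-\big((n+1)\kappa+\kappa'\big)|X|^2\Big)\geq0.$$
We substitute
$$\dv X=e^G(D+wN),\qquad X(u)=e^GN,$$
$$\kappa'=e^{-G}w(1-G),\qquad\kappa''=e^{-G}\big(w'(1-G)-w^2(2-G)\big).$$
The terms containing $w^2|N|^2$ cancel. Also $(n+1)G+w(1-G)\geq w(nG+1)$, because $0\leq w\leq1$. The result is
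\begin{equation}\label{BK}
\int e^G\Big(G|D|^2+2w\re(D\overline N)+w'(1-G)|N|^2-w(nG+1)|Y|^2\Big)\geq0.
\end{equation}
The integrand here is bounded, although its first three terms need not be bounded separately.

\subsection*{The estimate}
Subtract the integrand of \eqref{BK} from \eqref{norm}, and use $D=n\theta+R$. With
$$q=\frac{w^2}{w'}-G=\frac{e^{mG}-1-mG}m\geq\frac m2G^2,$$
we obtain
\begin{equation}\label{sub}
\begin{aligned}
n^2\int H''|h|^2\geq\int e^G\Big(&q|R|^2-2n\theta G\re R-n^2\theta^2G-2n\theta w\re N\\
&+w'G|N|^2+w(nG+1)|Y|^2\Big).
\end{aligned}
\end{equation}
Each term on the right is now bounded, since $q=O(x^2)$. We discard $w'G|N|^2$. From $|Y+\nabla u|^2\geq0$ we have
$$|Y|^2\geq-2\re N-|\nabla u|^2 .$$

Let $P$ and $Q$ be the functions of $u$ that vanish at $-\infty$ and satisfy $P'=e^Gw(nG+1)$ and $Q'=e^G\theta w$. They are smooth in $x$, and
\begin{equation}\label{PQ}
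P=nGe^G-(n-1)(e^G-1),\qquad\frac m{m+1}(e^G-1)\leq Q\leq e^G-1.
\end{equation}
By \eqref{div}, the remaining terms of \eqref{sub} that involve $N$ or $Y$ contribute at least
$$\int\Big(-2(P+nQ)'\re N-P'|\nabla u|^2\Big)=\int\Big(2(P+nQ)(n\theta+\re R)-nP\Big).$$
Therefore
$$n^2\int H''|h|^2\geq\int\big(e^Gq|R|^2+2b\re R+c\big),$$
where
$$b=P+nQ-n\theta Ge^G,\qquad c=2n\theta(P+nQ)-nP-n^2\theta^2Ge^G.$$

We have $0\leq G\leq A_++\log2$, so $|b|\leq CG$. Consequently
$$e^Gq|R|^2+2b\re R\geq-\frac{b^2}q\geq-\frac Cm.$$
If $\theta$ is replaced by $1$ and $Q$ by $e^G-1$, then $c$ becomes
$$2n\big(nGe^G+e^G-1\big)-n^2Ge^G+n(n-1)(e^G-1)-n^2Ge^G=n(n+1)(e^G-1).$$
By \eqref{theta} and \eqref{PQ}, this replacement changes $c$ by at most $C/m$. Dividing by $n^2$ proves the proposition. \qed

\section{\bf The proof of proposition \ref{visc}}

Suppose first that $\omega$ is rational. For large $m$ and $s\geq0$, put
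$$V^{(m)}(s)=\min\Big\{\int H(u_S)\ :\ S\in H^0(M,L_m),\ u_S(p)=s\Big\}.$$
By \eqref{C0} and \eqref{theta},
\begin{equation}\label{coer}
\sup u_S\leq2\int H(u_S)+C_0 ,
\end{equation}
so the minimum is attained. Multiplying $S$ by a constant and using $0\leq H'\leq1$, we see that $V^{(m)}$ is $1$-Lipschitz.

\begin{lemma}\label{approx}
$V^{(m)}\to V$ locally uniformly as $m\to\infty$.
\end{lemma}

\begin{proof}
It is enough to prove pointwise convergence. The function $u_S-s$ is admissible in \eqref{defV}, so \eqref{theta} gives $V^{(m)}\geq\frac m{m+1}V$.

For the other direction we use the following form of the Ohsawa--Takegoshi theorem \cite{OT,De}. There are constants $C_1,C_2$, depending only on $(M,\omega)$, with this property. If a line bundle has a singular metric that is finite at $p$ and has curvature current at least $C_1\omega$, then every unit vector at $p$ extends to a global holomorphic section whose squared $L^2$ norm is at most $C_2$.

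Let $\psi$ be a minimizer for $V(s)$. After subtracting a nonnegative constant, we may assume $\psi(p)=0$. Fix $0<\delta<1$ and put $\psi_\delta=(1-\delta)\psi$. The metric $|\cdot|^2e^{-m\psi_\delta}$ on $L_m$ has curvature at least $m\delta\omega$. So for large $m$ there is a section $S_0$ with
$$|S_0(p)|=1,\qquad\int|S_0|^2e^{-m\psi_\delta}\leq C_2 .$$
Let $S=e^{ms/2}S_0$. Then $u_S(p)=s$ and
$$1+|S|^2\leq e^{m(\psi_\delta+s)_+}\big(1+|S_0|^2e^{-m\psi_\delta}\big).$$
By Jensen's inequality,
$$V^{(m)}(s)\leq\int G(u_S)\leq\int(\psi_\delta+s)_++\frac{\log(1+C_2)}m .$$
Let $m\to\infty$, and then $\delta\to0$.
\end{proof}

Let $\phi$ and $s$ be as in the proposition. We may assume $\phi''(s)>0$. Subtracting $(t-s)^4$ from $\phi(t)$, we may also assume that $V-\phi$ has a strict local minimum at $s$. By Lemma \ref{approx}, $V^{(m)}-\phi$ has local minima at points $s_m\to s$.

Let $S$ be a minimizer for $V^{(m)}(s_m)$, and write $u=u_S$. By \eqref{coer}, $u$ is bounded above independently of $m$. Take $T$ and $h$ from Proposition \ref{L2}, and put $\Lambda=\int H'h=\int H''|h|^2$. The function
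$$\tau\longmapsto\int H(u_{S+\tau T})-\phi\big(u_{S+\tau T}(p)\big)$$
is smooth near $\tau=0\in\mathbb C$ and has a local minimum there. On $\{S\neq0\}$ we have $u_{S+\tau T}=u+\frac1m\log|1+\tau h|^2$. Applying $\partial_\tau$ and $\partial_\tau\partial_{\overline\tau}$ at $\tau=0$ gives
$$\Lambda=\phi'(s_m)h(p),\qquad\qquad\Lambda\geq\phi''(s_m)|h(p)|^2 .$$
Hence $\phi''(s_m)\Lambda^2\leq\phi'(s_m)^2\Lambda$. Since $\Lambda\geq0$, it follows that
\begin{equation}\label{second}
\phi''(s_m)\,\Lambda\leq\phi'(s_m)^2 .
\end{equation}

To bound $\Lambda$ from below, note that
$$e^G-1\geq(e^u-1)_+=u_++\int_0^\infty e^t(u-t)_+\,dt.$$
The function $u-s_m$ is admissible in \eqref{defV} for every value of the parameter. So $\int(u-t)_+\geq V(s_m-t)$ for $0\leq t\leq s_m$, and therefore $\int(e^G-1)\geq J(s_m)$. Proposition \ref{L2} now gives
$$\Lambda\geq\frac{n+1}nJ(s_m)-\frac Cm .$$
Insert this in \eqref{second} and let $m\to\infty$. This settles the rational case.

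For general $\omega$, Bochner's theorem gives $H^{2,0}(M)=0$. Thus rational K\"ahler forms $\omega'$ exist arbitrarily close to $\omega$ in $C^2$. Let $\delta>0$ be small and rational. If $\omega'$ is close enough to $\omega$, then $\omega_\delta=(1-\delta/2)\omega'$ satisfies \eqref{ric}, and $(1-\delta)\omega\leq\omega_\delta\leq\omega$. In particular,
$$(1-\delta)\PSH(\omega)\subset\PSH(\omega_\delta)\subset\PSH(\omega).$$
So the function $V_\delta$ attached to $\omega_\delta$ satisfies
$$V_\delta(t)\geq(1-\delta)^nV(t),\qquad V_\delta\big((1-\delta)t\big)\leq(1-\delta)^{1-n}V(t).$$
Hence $V_\delta\to V$ locally uniformly, and the same holds for the functions \eqref{defJ}. As before, $V_\delta-\phi$ has local minima at points tending to $s$. Apply the rational case at these points, with a constant added to $\phi$, and let $\delta\to0$. \qed

\section{\bf The proof of theorem \ref{main}}

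We begin with regularity. Since $V$ is $1$-Lipschitz, a function $\phi$ as in Proposition \ref{visc} has $|\phi'(s)|\leq1$. On a compact subinterval of $(0,\infty)$, the function $J$ has a positive lower bound. So on that interval $\phi''(s)\leq C$, with $C$ independent of $\phi$ and $s$.

It follows that $V-Cs^2/2$ is concave there. Otherwise it would dip below one of its chords, and $V$ could be touched from below at an interior point by a parabola with second derivative larger than $C$. As $V$ is also convex, $v=V'$ exists and is locally Lipschitz on $(0,\infty)$. By Lemma \ref{basic}, $v>0$.

At a point where $v$ is differentiable, apply Proposition \ref{visc} to the second order Taylor polynomial of $V$, lowered by $\epsilon(t-s)^2$, and let $\epsilon\to0$. This gives
\begin{equation}\label{ode}
(n+1)\,v'J\leq n\,v^2\qquad\text{almost everywhere.}
\end{equation}

Introduce the variable $y=1-e^{-s}\in(0,1)$, and put
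$$I(y)=\int_0^se^{-t}v(t)\,dt .$$
Integration by parts in \eqref{defJ} gives $J=e^sI$. Moreover $I_y=v$ and $I_{yy}=e^sv'$. So \eqref{ode} says that $(n+1)II_{yy}\leq nI_y^2$. In other words,
$$\Psi=I^{1/(n+1)}\quad\text{is a concave function of }y,\qquad\Psi(0)=0.$$
Now
\begin{equation}\label{prod}
\frac{v(s)}{v_{FS}(s)}=\frac{I_y}{y^n}=(n+1)\Big(\frac\Psi y\Big)^n\,\Psi_y .
\end{equation}
Both $\Psi/y$ and $\Psi_y$ are positive and nonincreasing. This proves the monotonicity.

Being monotone, $v/v_{FS}$ has a limit as $s\to0$, and \eqref{small} identifies this limit as $(2\pi)^n/\int_M\omega^n$. Since $V$ is convex and $s-C_0\leq V(s)\leq s$, we have $v(s)\to1$ as $s\to\infty$. In particular $v\geq v_{FS}$ everywhere.

Suppose that $v(s_0)=v_{FS}(s_0)$. Then the product \eqref{prod} is constant for $s\geq s_0$, so $\Psi/y$ is constant for $y$ near $1$. A concave function with this property and with $\Psi(0)=0$ is linear. Hence $v\equiv v_{FS}$, and $\int_M\omega^n=(2\pi)^n$. By \cite[Theorem 1.1]{Z}, a K\"ahler manifold satisfying \eqref{ric} with this volume is holomorphically isometric to $(\mathbb P^n,\omega_{FS})$. Conversely, on $\mathbb P^n$ both limits equal $1$, so $v\equiv v_{FS}$.

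Finally, let $\psi$ be a minimizer for $V(s)$. The convex function $t\mapsto\int(\psi+t)_+$ lies above $V$ and touches it at $s$. Its left and right derivatives at $s$ are $\mu\{\psi>-s\}$ and $\mu\{\psi\geq-s\}$, so $v(s)$ lies between them. \qed

\section{\bf The proofs of theorems \ref{mean} and \ref{alpha}}

\begin{proof}[Proof of Theorem \ref{mean}]
Choose $p$ with $\psi(p)=0$. By Theorem \ref{main}, for every $s>0$,
\begin{equation}\label{hinge}
\int(\psi+s)_+\geq V_p(s)\geq\int_0^sv_{FS}(t)\,dt=\int_{\mathbb P^n}(\psi_{FS}+s)_+\,d\mu_{FS}.
\end{equation}
If $\Phi$ is bounded below, there is a nonnegative measure $\nu$ on $(0,\infty)$ such that
$$\Phi(t)=\Phi(-\infty)+\int(t+s)_+\,d\nu(s)\qquad\text{for }t\leq0 .$$
Integrating \eqref{hinge} against $\nu$ proves the inequality. For general $\Phi$, apply this to $\max(\Phi,-k)$ and let $k\to\infty$. The two special cases follow because $e^{\psi_{FS}}$ has density $n(1-t)^{n-1}$ on $[0,1]$.

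If $\Phi$ is bounded below, $\Phi''>0$, and equality holds, then \eqref{hinge} is an equality for some $s>0$. Thus $v_p=v_{FS}$ on $(0,s)$, and Theorem \ref{main} identifies $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{berg}]
The curvature assumption implies that $\frac1d\log(|\sigma|^2/\sup|\sigma|^2)$ belongs to $\PSH(\omega)$. Theorem \ref{mean} with $\Phi(t)=e^{dt}$ gives the estimate and its equality case. At each point, the evaluation map on $H^0(M,E)$ therefore has squared norm at most $\binom{n+d}n$, and its rank is at most that of $E$. So an orthonormal basis satisfies $\sum|\sigma_i|^2\leq\mathrm{rank}(E)\binom{n+d}n$. Integrate this over $M$.
\end{proof}

For Theorem \ref{alpha} we need the Moser--Trudinger inequality of Ding and Tian \cite{DT}, in its twisted form. Let $\varphi$ be smooth with $\omega+\ddb\varphi>0$, and put
$$\mu_t=\frac{(\omega+t\ddb\varphi)^n}{\int_M\omega^n},\qquad\mathcal E(\varphi)=\int_0^1\int_M\varphi\,d\mu_t\,dt .$$
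Under \eqref{ric},
\begin{equation}\label{MT}
\log\int e^{-(n+1)\varphi}\leq-(n+1)\mathcal E(\varphi).
\end{equation}
We recall how this follows from Berndtsson's convexity theorem \cite{B2}. Let $\varphi_t$ be the weak geodesic from $0$ to $\varphi$ \cite{C}. By \eqref{ric}, the volume forms $e^{-(n+1)\varphi_t}\omega^n$ define a semipositively curved family of metrics on $-K_M$. So $-\log\int e^{-(n+1)\varphi_t}$ is convex in $t$. It vanishes at $t=0$, where its derivative is $(n+1)\int\dot\varphi_0=(n+1)\mathcal E(\varphi)$, because $\mathcal E$ is affine along the geodesic. Evaluating at $t=1$ gives \eqref{MT}.

\begin{lemma}\label{mob}
Assume \eqref{ric}. If $\psi\in\PSH(\omega)$, $\sup\psi=0$ and $c>0$, then
$$\int\frac1{(1+ce^\psi)^{n+1}}\leq\frac1{1+c}.$$
Equality can occur only on $(\mathbb P^n,\omega_{FS})$.
\end{lemma}

\begin{proof}
Put
$$F(s)=\log(1+ce^s),\qquad\Phi_c(t)=\int_{-\infty}^t\big(1-(1+ce^s)^{-n-1}\big)\,ds .$$
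We claim that every $\psi\in\PSH(\omega)$ satisfies
\begin{equation}\label{claim}
\log\int(1+ce^\psi)^{-n-1}\leq-\int\Phi_c(\psi).
\end{equation}
Every such $\psi$ is a decreasing limit of smooth ones \cite{De,BK}, so we may assume that $\psi$ is smooth. Since $F$ is convex and $0<F'<1$, the function $\varphi=F(\psi)$ satisfies $\omega+\ddb\varphi>0$.

Let $s$ be a regular value of $\psi$. The functions $t\varphi$ and $tF'(s)\psi$ have the same differential along $\{\psi=s\}$. By Stokes' theorem,
$$\int_{\{\psi>s\}}(\omega+t\ddb\varphi)^n=\int_{\{\psi>s\}}\big(\omega+tF'(s)\ddb\psi\big)^n\geq\big(1-tF'(s)\big)^n\int_{\{\psi>s\}}\omega^n .$$
Therefore
\begin{align*}
(n+1)\mathcal E(\varphi)&=(n+1)\int_0^1\int_{\mathbb R}F'(s)\,\mu_t\{\psi>s\}\,ds\,dt\\
&\geq\int_{\mathbb R}\big(1-(1-F'(s))^{n+1}\big)\,\mu\{\psi>s\}\,ds=\int\Phi_c(\psi).
\end{align*}
Together with \eqref{MT}, this proves \eqref{claim}.

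The function $\Phi_c$ is positive and increasing, and $\Phi_c''>0$. By Theorem \ref{mean},
$$\int\Phi_c(\psi)\geq\int_0^1(1-t)^n\big(1-(1+ct)^{-n-1}\big)\frac{dt}t=\log(1+c),$$
with equality only on $\mathbb P^n$. To check the last identity, note that both sides vanish at $c=0$, and that the derivative of the integral in $c$ is
$$(n+1)\int_0^1\frac{(1-t)^n}{(1+ct)^{n+2}}\,dt=\frac1{1+c}. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{alpha}]
Multiply the inequality of Lemma \ref{mob} by $c^{a-1}$ and integrate over $c\in(0,\infty)$. We get
$$\frac{\Gamma(a)\Gamma(n+1-a)}{n!}\int e^{-a\psi}\leq\Gamma(a)\Gamma(1-a),$$
which is the assertion. Equality forces equality in Lemma \ref{mob} for almost every $c$. The value for $\psi_{FS}$ is computed from the density $n(1-t)^{n-1}$ of $e^{\psi_{FS}}$.
\end{proof}

\section{\bf Two examples}

We first return to the product of lines. Let $n\geq2$, and give $M=(\mathbb P^1)^n$ the metric
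$$\omega=\frac2{n+1}\sum_{j=1}^n\ddb\log(1+|z_j|^2),$$
for which $Ric(\omega)=(n+1)\omega$. Its diameter is $\pi\sqrt{n/(n+1)}$, while that of $\mathbb P^n$ is $\pi/\sqrt2$. So a geodesic ball of radius $\pi/\sqrt2$ does not fill $M$, and the analogue of $v_p\geq v_{FS}$ for geodesic balls is false.

The plurisubharmonic comparison is not affected. For instance, the function
$$\psi=-\frac2{n+1}\sum_{j=1}^n\log(1+|z_j|^2)$$
has $\int e^{d\psi}=(1+\frac{2d}{n+1})^{-n}$ for $d>-1$. For this $\psi$, the exponential estimates in Theorems \ref{mean} and \ref{alpha} reduce to Jensen's inequality for $t\mapsto\log(1+d/t)$ on $\{1,\dots,n\}$. This function is convex for $d>0$ and concave for $-1<d<0$, which accounts for the opposite directions of the two estimates.

The second example shows that the infimum in \eqref{defV} cannot be replaced by a fixed potential. On $\mathbb P^n$, take $\psi=\max(\psi_{FS},-1)$. Then $\mu\{\psi>-s\}/v_{FS}(s)$ equals $1$ for $s\leq1$ and exceeds $1$ for $s>1$. Thus the monotonicity in Theorem \ref{main} can fail for an individual $\psi$, even on the model space.

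\end{document}
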